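\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\G{\boldsymbol G}
\newcommand\SIGMA{\boldsymbol\sigma}
\newcommand\E{\mathbb E}
\newcommand\pr{\mathbb P}
\newcommand\RR{\mathbb R}
\newcommand\one{\mathbf 1}
\newcommand\cS{\mathcal S_k}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cQ{\mathcal Q}
\newcommand\cT{\mathcal T}
\newcommand\dc{d_{k,\mathrm{cond}}}
\newcommand\dk{d_{k,\mathrm{col}}}
\newcommand\eps{\varepsilon}
\newcommand\bck[1]{\left\langle #1\right\rangle}
\DeclareMathOperator\Var{Var}
\DeclareMathOperator\av{av}
\DeclareMathOperator\Po{Po}

\begin{document}

\title{The condensed phase of random graph coloring}
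\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cavity method predicts that the $k$-colorings of a sparse random graph undergo a condensation transition strictly before they cease to exist, and that from then on most of them lie in a bounded number of clusters with Poisson--Dirichlet weights [Krzakala et al., PNAS 2007]. We prove this for every $k\ge3$. The condensation threshold is strictly smaller than the colorability threshold. At every average degree between the two, the overlaps of random colorings converge to a non-degenerate ultrametric array, whose clusters have Poisson--Dirichlet weights. We also prove that a randomly colored random graph has a local weak limit at every average degree below the colorability threshold, and that the number of colorings is given by the zero-temperature M\'ezard--Parisi formula. All results concern the uniform distribution on proper colorings, without any perturbation.
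\end{abstract}

\maketitle

\section{Introduction and results}

\noindent{\em Throughout, $k\ge3$ and $d>0$ are fixed and $\G=\G(n,m)$ is a uniformly random graph with vertex set $[n]$ and $m$ edges. By default $m=\lceil dn/2\rceil$. An event holds w.h.p.\ if its probability tends to one as $n\to\infty$.}

\subsection{Background and motivation}
Let $\cS(G)$ be the set of proper $k$-colorings of a graph $G$ and let $Z_k(G)=|\cS(G)|$. Two values of $d$ govern the behavior of a random element of $\cS(\G)$. The first is the colorability threshold
$$\dk=\sup\{d:\G\text{ is $k$-colorable w.h.p.}\},$$
whose study goes back to Erd\H os and R\'enyi~\cite{ER}. It is the lower limit of the sharp threshold sequence of~\cite{AF}. The second is the condensation threshold
\begin{equation}\label{eqdc}
\dc=\inf\Big\{d>0:\limsup_{n\to\infty}\E[Z_k(\G)^{1/n}]<k(1-1/k)^{d/2}\Big\}.
\end{equation}
Both are $(2k-1)\ln k+O(1)$ for large $k$~\cite{Cond,Covers}, and a variational formula for $\dc$ is known for all $k$~\cite{CKPZ}.

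The regime $d<\dc$ is well understood. Coja-Oghlan, Efthymiou and Jaafari~\cite{CEJ} proved for large $k$ that a random coloring of $\G$ looks locally like a uniform coloring of a Galton--Watson tree, and that two random colorings are asymptotically uncorrelated. Coja-Oghlan, Kapetanopoulos and M\"uller~\cite{CKM} extended this to all $k\ge3$. The proofs compare $\G$ with a planted model, and this comparison fails beyond $\dc$.

The physics predictions for larger $d$ are as follows~\cite{pnas,ZK}. There should be a non-empty \emph{condensed phase} $\dc<d<\dk$. In this phase a bounded number of clusters should contain almost all colorings, and their relative sizes should follow a Poisson--Dirichlet law. In particular, the correlation between two random colorings should remain random as $n\to\infty$. This is called \emph{replica symmetry breaking}.

To our knowledge, the only part of this picture that had been proved for graph coloring is the inequality $d_{3,\mathrm{cond}}<d_{3,\mathrm{col}}$. It follows from the Kesten--Stigum bound $d_{3,\mathrm{cond}}\le4$ and the analysis of a coloring algorithm in~\cite{AM}. The closest results concern a different model, random regular NAE-SAT with long clauses. There, elaborate moment computations yield the free energy~\cite{SSZ}, the dominance of boundedly many clusters~\cite{NSS} and the local limit~\cite{SS}. At positive temperature, Panchenko~\cite{PPotts} recently proved the M\'ezard--Parisi formula for the free energy of the Potts antiferromagnet on $\G$ (see also~\cite{OAIMP}). His proof describes the Gibbs measure of a perturbed model along a subsequence.

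\subsection{Results}
Our first result is that the condensed phase exists.

\begin{theorem}\label{T:gap}
For every $k\ge3$ we have $\dc<\dk$.
\end{theorem}

Given that $\G$ is $k$-colorable, let $\SIGMA,\SIGMA_1,\SIGMA_2,\ldots$ be independent uniformly random $k$-colorings of $\G$. Write $\partial^\omega(G,v,\sigma)$ for the ball of radius $\omega$ around $v$, rooted at $v$ and colored by $\sigma$.

\begin{theorem}\label{T:local}
Let $k\ge3$ and $d<\dk$. There is a random $k$-coloring $\boldsymbol\tau$ of the $\Po(d)$ Galton--Watson tree $(\boldsymbol T,o)$ such that for every $\omega\ge0$ and every rooted colored graph $\Gamma$,
$$\frac1n\big|\{v\in[n]:\partial^\omega(\G,v,\SIGMA)\cong\Gamma\}\big|\longrightarrow\pr[\partial^\omega(\boldsymbol T,o,\boldsymbol\tau)\cong\Gamma]\qquad\text{in probability}.$$
\end{theorem}

The \emph{overlap matrix} of $\sigma,\tau\in[k]^n$ has entries $\rho_{ij}(\sigma,\tau)=|\sigma^{-1}(i)\cap\tau^{-1}(j)|/n$. We measure the correlation of $\sigma$ and $\tau$ by
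$$R(\sigma,\tau)=\frac{k^2}{k-1}\sum_{i,j\in[k]}\big(\rho_{ij}(\sigma,\tau)-k^{-2}\big)^2.$$
For colorings with equal class sizes, $R=0$ means that they are uncorrelated, and $R=1$ that they agree up to a permutation of the colors. A random array $(R_{ab})_{a,b\ge1}$ in which $R_{12}$ has law $\zeta$ satisfies the \emph{Ghirlanda--Guerra identities}~\cite{GG} if for all $l\ge1$,
\begin{equation}\label{eqGG}
\text{the law of $R_{1,l+1}$ given $(R_{ab})_{a<b\le l}$ is}\quad\frac1l\Big(\zeta+\sum_{a=2}^l\delta_{R_{1a}}\Big).
\end{equation}

\begin{theorem}\label{T:overlap}
Let $k\ge3$ and $d<\dk$. The array $(R(\SIGMA_a,\SIGMA_b))_{a,b\ge1}$ converges in distribution. The limit satisfies~\eqref{eqGG} and is ultrametric: $R_{12}\ge\min\{R_{13},R_{23}\}$ almost surely. The law $\zeta_d$ of $R_{12}$ equals $\delta_0$ if $d\le\dc$, and it is not a point mass if $d>\dc$.
\end{theorem}

For $0<x<1$, the Poisson--Dirichlet law $\mathrm{PD}(x)$ is the law of the ranked points of a Poisson process on $(0,\infty)$ with intensity $t^{-1-x}\,dt$, divided by their sum.

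\begin{corollary}\label{C:PD}
Let $k\ge3$ and $\dc<d<\dk$. There exists $q>0$ with $\zeta_d(\{q\})=0$ and $x=\zeta_d([0,q))\in(0,1)$. For every such $q$ there is a random partition of $\cS(\G)$ into clusters with the following properties.
\begin{enumerate}
\item W.h.p., $\SIGMA_1$ and $\SIGMA_2$ lie in the same cluster if and only if $R(\SIGMA_1,\SIGMA_2)\ge q$.
\item The ranked cluster sizes, divided by $Z_k(\G)$, converge in distribution to $\mathrm{PD}(x)$.
\end{enumerate}
\end{corollary}

We do not compute $\zeta_d$. In particular, we do not decide whether it has exactly two atoms, as the one-step ansatz of~\cite{pnas} has it. Also, Theorem~\ref{T:local} concerns the local statistics of one random coloring. It does not assert convergence of the joint local statistics of several colorings, which~\cite{CEJ} obtains below $\dc$.

\subsection{An application}
Let $\Phi_\beta(d)$ be the limiting free energy of the Potts antiferromagnet on $\G$ at inverse temperature $\beta$ (see Section~\ref{S:prelim}), and let $s(d)=\inf_{\beta<\infty}\Phi_\beta(d)$.

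\begin{theorem}\label{T:entropy}
Let $k\ge3$. For every $d<\dk$, $n^{-1}\ln Z_k(\G)$ converges to $s(d)$ in probability. The function $s$ is continuously differentiable on $(0,\dk)$.
\end{theorem}

By~\cite[Theorem~2.4]{PPotts}, $\Phi_\beta(d)$ is the infimum of the M\'ezard--Parisi functional over hierarchical trial laws. Thus Theorem~\ref{T:entropy} gives a variational formula for the number of colorings in the whole colorable regime.

\subsection{Techniques and outline}
In spin glass theory the identities~\eqref{eqGG} are usually enforced by adding weak random interactions to the model. Our starting point is that $\G$ already contains such interactions. A path of length $\ell$ whose inner vertices have degree two couples the colors of its ends with strength $(1-k)^{-\ell}$, and $\G$ has linearly many such paths for every $\ell$. In Section~\ref{S:local} we prove that the color statistics of all small trees in $\G$ converge to deterministic limits. In Section~\ref{S:GG} we continue the resulting identities analytically in the coupling strengths, and show that trees generate enough functions of the overlap to give~\eqref{eqGG}. The general route from differentiability of the free energy to~\eqref{eqGG} is familiar from mixed $p$-spin models~\cite{Pbook}.

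The hard constraints are the other difficulty, because a single edge can destroy almost all colorings. In Section~\ref{S:pivot} we show that, with rare exceptions, this happens only if a few \emph{random} edges would have done comparable damage. We use this to count colorings in Section~\ref{S:entropy}, and to prove Theorem~\ref{T:gap} in Section~\ref{S:cond}. Section~\ref{S:RSB} rules out a single dominant cluster; compare~\cite{AC} for mixed $p$-spin models.

Two devices in Sections~\ref{S:pivot} and~\ref{S:entropy} come from the recent work on the satisfiability conjecture~\cite{Car,OAIsat,Zak}: simulating a short constraint by several ordinary ones, and bounding the fluctuations of a hitting time by deletion delays. For $k$-SAT, the threshold was linked to positive temperature in~\cite{OAIsat,Psat}. Lemma~\ref{L:kernel} uses the spreadness argument known from sunflower problems~\cite{ALWZ}.

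\section{Preliminaries}\label{S:prelim}

\subsection{Notation}
The letter $C$ denotes constants that depend only on $k$ and may change from line to line. We assume that $n$ is large. For a set $E$ of edges on $[n]$, $\cS(E)$ is the set of $\sigma\in[k]^n$ under which no edge of $E$ is monochromatic. For colors $c,c'$ let $K(c,c')=k\one\{c=c'\}-1$.

For $\beta\in(0,\infty]$ put $\kappa=1-e^{-\beta}$. For a multigraph $G$ on $[n]$ and $S\subset[k]^n$ let
$$Z_\beta(G,S)=\sum_{\sigma\in S}\prod_{uv\in G}\big(1-\kappa\one\{\sigma(u)=\sigma(v)\}\big),\qquad Z_\beta(G)=Z_\beta(G,[k]^n).$$
The Gibbs measure is $\mu(S)=Z_\beta(G,S)/Z_\beta(G)$; we take it to be uniform on $[k]^n$ if the denominator vanishes. For $\beta=\infty$ it is the uniform distribution on $\cS(G)$. We write $\bck\cdot$ for the average over independent samples $\SIGMA,\SIGMA_1,\SIGMA_2,\ldots$ from $\mu$, called \emph{replicas}.

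A \emph{random edge} is a uniformly random $2$-subset of $[n]$. Let $e_1,e_2,\ldots$ be independent random edges and let $\hat\G_t$ be the multigraph with edges $e_1,\ldots,e_t$. For $t=O(n)$ it is simple with probability $\Omega(1)$, and given this it is distributed as $\G(n,t)$. Put $M=4k^2n$. Any $\sigma$ makes a random edge monochromatic with probability at least $1/(2k)$, so
\begin{equation}\label{eqfirst}
\pr[Z_k(\hat\G_{M/2})>0]\le k^ne^{-kn}\le e^{-n}.
\end{equation}
In particular, $\dk\le4k^2$.

\subsection{Interpolation}
For $\beta<\infty$ the limit $\Phi_\beta(d)=\lim n^{-1}\E\ln Z_\beta(\G)$ exists~\cite{BGT,CDGS}. One edge changes $\ln Z_\beta$ by at most $\beta$. Hence $\Phi_\beta$ is continuous, and $n^{-1}\ln Z_\beta\to\Phi_\beta(d)$ in probability whenever $2m/n\to d$, whether or not loops and multiple edges are allowed. We set $\Phi_\infty=s$.

\begin{lemma}[\cite{BGT}]\label{L:interp}
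Let $\beta<\infty$ and let $p=\sum_j\alpha_jp_j$ be a mixture of distributions on $[n]$. Start from any positive weight function on $[k]^n$ and add some number of independent edges. The expected logarithm of the total weight is at least as large if both ends of each edge are drawn independently from $p$ as it is if each edge picks $j$ with probability $\alpha_j$ and then draws both ends from $p_j$.
\end{lemma}
\begin{proof}
An edge $uv$ decreases the logarithm by $\sum_{i\ge1}\kappa^i\bck{\one\{\SIGMA(u)=\SIGMA(v)\}}^i/i$. This kernel is positive semidefinite, so its quadratic form is convex. Exchange the edges one at a time.
\end{proof}

The next bound is the upper bound of~\cite{CDGS} (see also~\cite[Theorem~2.4]{PPotts}) for a trial law with two levels, where the first parameter is sent to zero.

\begin{lemma}\label{L:1rsb}
Let $(T_i,\eta_i)_{i\ge1}$ be i.i.d., where $\eta_i$ is a probability vector on $[k]$ and $T_i$ takes values in a Polish space. Let $D\sim\Po(d)$ be independent of them, and let $\E_T$ be the expectation given $D$ and all $T_i$. For $\beta<\infty$ and $0<x<1$,
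$$x\Phi_\beta(d)\le\E\ln\E_T\Big(\sum_{c\in[k]}\prod_{i\le D}(1-\kappa\eta_i(c))\Big)^x-\frac d2\,\E\ln\E_T(1-\kappa\,\eta_1\cdot\eta_2)^x.$$
\end{lemma}

\subsection{Ultrametricity}

\begin{theorem}[{\cite{Pultra}, \cite[Chapter~2]{Pbook}}]\label{T:Pan}
Let $R_{ab}$ be the inner products of i.i.d.\ samples from a random probability measure $\cG$ on a bounded subset of a separable Hilbert space. If~\eqref{eqGG} holds, then the array is ultrametric, its law is determined by $\zeta$, and $\cG$ is concentrated on the sphere of squared radius $\max\operatorname{supp}\zeta$.
\end{theorem}

By the Dovbysh--Sudakov theorem~\cite[Chapter~1]{Pbook}, this applies to the off-diagonal part of any bounded, exchangeable, positive semidefinite array. Suppose that $x=\pr[R_{12}<q]\in(0,1)$. By ultrametricity the relation $R_{ab}\ge q$ partitions $\mathbb N$. By~\eqref{eqGG}, the element $l+1$ joins a given block of size $j$ of $[l]$ with probability $(j-x)/l$. This is the Chinese restaurant process with parameters $(x,0)$. It has infinitely many blocks, their frequencies sum to one, and the ranked frequencies have law $\mathrm{PD}(x)$~\cite[Chapter~3]{Pit}.

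\section{Pivotal edges}\label{S:pivot}

A \emph{valuation} is a non-decreasing function $F$ from the subsets of $[k]^n$ to $\RR\cup\{-\infty\}$ such that
$$F(S\cup S')\le\max\{F(S),F(S')\}+1.$$
The binary logarithm of a measure is an example. We call $F$ \emph{$x$-fragile} if a set $E$ of $\lfloor x^{1/4}\rfloor$ independent random edges satisfies $F(\cS(E))\le F([k]^n)-x/4$ with probability at least $1/2$.

Fix a multigraph on $[n]$ and one of its edges $e=\{u,v\}$. Let $W$ be the set of vertices within distance $8$ of $\{u,v\}$ and let $V'=[n]\setminus W$. Let $B$ be the set of edges that meet $W$ and let $b=|B|$. Then $|W|\le b+1$. Suppose that for each $A$ in some family of subsets of $B\setminus\{e\}$ we are given a valuation $F_A$ that \emph{ignores $W$}: for $S\subset[k]^{V'}$, the value $F_A(\{\xi\}\times S)$ does not depend on $\xi\in[k]^W$. For a permutation $\pi$ of $V'$ let $A^\pi$ be the image of $A$ and put
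\begin{equation}\label{eqFpi}
F^\pi(S)=\max_AF_A(S\cap\cS(A^\pi)).
\end{equation}

\begin{proposition}\label{P:pivot}
There is $x_0=x_0(k)$ with the following property. If $x_0\le x\le M$, $b\le x^{1/40}$, $B$ contains at most one cycle and $\pi$ is uniformly random, then
$$\pr\big[F^\pi(\cS(e))\le F^\pi([k]^n)-x\text{ and $F^\pi$ is not $x$-fragile}\big]\le C^bx^{-3}.$$
\end{proposition}

Put $L=120$. The first step is to find $L$ disjoint ways of repairing a monochromatic edge. This is where $k\ge3$ is needed.

\begin{lemma}\label{L:recolor}
Suppose that $B$ contains at most one cycle. Let $A\subset B\setminus\{e\}$, and let $\xi\in[k]^W$ be proper on the edges of $A$ inside $W$, with $\xi(u)=\xi(v)$. There are $\xi_1,\ldots,\xi_L\in[k]^W$, proper on these edges and on $e$, such that the sets
$$Y_j=\{y\in V':\{w,y\}\in A\text{ for some $w\in W$ with }\xi_j(w)\ne\xi(w)\}$$
are pairwise disjoint, and each of their vertices lies on exactly one edge of $A$.
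\end{lemma}
\begin{proof}
Take a breadth-first spanning forest of $B$ with roots $u$ and $v$. At most one edge $f\in A$ lies outside the forest, and $f$ does not join $u$ and $v$. For a root $o$ and a color $c\ne\xi(u)$, the \emph{branch} $(o,c)$ consists of $o$, its children of color $c$, and their descendants. There are $2(k-1)$ branches. A root lies in $k-1$ of them and any other vertex in at most one. So $f$ meets at most $k<2(k-1)$ branches. Fix a branch $(o,c_1)$ that $f$ does not meet.

Given colors $c_2,\ldots,c_8$ with $c_{h+1}\ne c_h$, pick any $c_9\ne c_8$. Let $U_0=\{o\}$, and for $1\le h\le8$ let $U_h$ be the set of children of color $c_h$ of the vertices in $U_{h-1}$. Recolor $U_h$ with $c_{h+1}$ for $0\le h\le 8$. Then $e$ is no longer monochromatic, and $f$ is unaffected. Every child that has the new color of its parent is itself recolored, so no forest edge inside $W$ becomes monochromatic.

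Only vertices of depth $8$ have neighbors in $V'$. The $A$-neighbors of $U_8$ in $V'$ are children of $U_8$ and do not lie on $f$. Distinct sequences $c_2,\ldots,c_8$ give disjoint sets $U_8$, and there are $(k-1)^7\ge L$ sequences.
\end{proof}

A \emph{ban} $(y,c)$ is the requirement $\sigma(y)\ne c$. A \emph{test of size $r$} consists of $r$ bans with prescribed colors at independent uniformly random vertices of $V'$.

\begin{lemma}\label{L:kernel}
Let $\varphi$ be a non-increasing function of sets of bans, let $t>0$, and let $N\ge1$ be an integer. Let $\omega=(\omega_1,\ldots,\omega_L)$ consist of tuples of independent uniform vertices of $V'$, of total length at most $b$. Prescribe two colors for each entry. Let $\cB(\omega)$ ban the first color at every entry. Let $\cB^j(\omega)$ ban the second color at the entries of $\omega_j$ and the first color at all others. Let $\cE$ be the set of $\omega$ such that
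\begin{enumerate}
\item $\varphi(\cB^j(\omega))\le\varphi(\cB(\omega))-t$ for all $j\in[L]$, and
\item $\pr_\cT[\varphi(\cB(\omega)\cup\cT)\le\varphi(\cB(\omega))-t]<1/2$ for every test $\cT$ of size $2LNb$.
\end{enumerate}
Then $\pr[\omega\in\cE]\le N^{-L}$.
\end{lemma}
\begin{proof}
Suppose not. Choose $J\subset[L]$ and $a_J$ to maximize $N^{-|J|}\pr[\cE\mid\omega_J=a_J]$. The maximum exceeds $N^{-L}$, so $J\ne[L]$ and $p=\pr[\cE\mid\omega_J=a_J]>0$. By maximality, fixing any $i$ further coordinates leaves a conditional probability of at most $N^ip$.

Let $h=L-|J|$ and $N'=2LN$. For each $j\notin J$ draw $N'$ independent copies of $\omega_j$. Let $\nu$ count the ways of choosing one copy for each $j\notin J$ so as to extend $a_J$ to a point of $\cE$. Then $\E\nu=N'^hp$. Two choices that share exactly $i$ copies both succeed with probability at most $N^ip^2$. Hence
$$\E\nu^2\le(\E\nu)^2(1+N/N')^h\le2(\E\nu)^2,$$
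and so $\pr[\nu>0]\ge1/2$.

Fix $j\notin J$. Let $\cT$ ban the second colors on the copies of $\omega_j$ and the first colors on all other copies; pad it to size $2LNb$. Among the points of $\cE$ that extend $a_J$, let $a$ maximize $\varphi(\cB(a))$. If $\nu>0$, then $\cB(a)\cup\cT\supset\cB^j(\omega)$ for some $\omega\in\cE$ that extends $a_J$. Thus
$$\varphi(\cB(a)\cup\cT)\le\varphi(\cB(\omega))-t\le\varphi(\cB(a))-t.$$
This contradicts condition (2) for $a$.
\end{proof}

\begin{lemma}\label{L:replace}
Let $F$ be a valuation, $|V'|\ge n/2$ and $1\le r\le n/16$. Suppose that the set of maps obeying a certain test of size $r$ has value at most $f$ with probability at least $1/2$. Then a set $E$ of $512r^4$ random edges has $F(\cS(E))\le f+r$ with probability at least $1/4$.
\end{lemma}
\begin{proof}
Let $\eps=1/(4r)$. For $S\subset[k]^n$, a color $c$ and a level $f'$, let $U$ be the set of $y\in V'$ with $F(S\cap\{\sigma(y)\ne c\})\le f'$. If $\sigma(y)\neq\sigma(y')$, then one of these colors differs from $c$. So every edge $e'\subset U$ satisfies $F(S\cap\cS(e'))\le f'+1$.

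If $|U|>\eps|V'|$, a random edge lies in $U$ with probability at least $\eps^2/8$. Then $8\eps^{-3}=512r^3$ random edges include one in $U$ with probability at least $1-\eps$. Whatever the size of $U$, it follows that replacing one random ban by $512r^3$ random edges, and raising the level by one, lowers the probability of being at or below the level by at most $\eps$. Replace the $r$ bans in turn, each time conditioning on all other constraints.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:pivot}]
Let $N=\lceil x^{1/40}\rceil$ and $r=2LNb$. Consider the at most $C^b$ pairs $(A,\xi)$ in which $\xi\in[k]^W$ is proper on the edges of $A$ inside $W$. The \emph{value} of a pair is $F_A(S_{A,\xi})$, where $S_{A,\xi}$ consists of the extensions of $\xi$ that obey the bans $(\pi(y),\xi(w))$ for $\{w,y\}\in A$, $w\in W$, $y\in V'$.

Call a pair with $\xi(u)=\xi(v)$ \emph{exceptional} if each of the $L$ recolorings from Lemma~\ref{L:recolor} lowers its value by at least $x/2$, but no test of size $r$ does so with probability at least $1/2$. The vertices of $V'$ covered by $B$ are mapped by $\pi$ to a uniform tuple of distinct vertices. Since $b^2\le|V'|$, its law is at most twice the law of a tuple of independent vertices. Condition on the entries outside $Y_1\cup\dots\cup Y_L$ and apply Lemma~\ref{L:kernel}. This shows that a given pair is exceptional with probability at most $2N^{-L}\le2x^{-3}$.

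Now suppose that no pair is exceptional and that $F^\pi(\cS(e))\le f_0-x$, where $f_0=F^\pi([k]^n)$. We show that $F^\pi$ is $x$-fragile, and we may assume that $f_0>-\infty$. Call a pair \emph{heavy} if its value is at least $f_0-x/2$. Every pair with $\xi(u)\ne\xi(v)$ has value at most $f_0-x$. So a heavy pair has $\xi(u)=\xi(v)$, and all its recolorings lower its value by at least $x/2$. Hence some test brings its value down to $f_0-x/2$ with probability at least $1/2$. By Lemma~\ref{L:replace}, a batch of $512r^4$ random edges brings it down to $f_0-x/2+r$ with probability at least $1/4$.

Let $E$ consist of $Cb$ batches. With probability at least $1/2$, this reduction occurs for all heavy pairs at once. In that case
$$F^\pi(\cS(E))\le f_0-x/2+r+\lceil|W|\log_2k\rceil\le f_0-x/4.$$
Finally, $|E|\le Cx^{9/40}\le\lfloor x^{1/4}\rfloor$ if $x_0$ is large.
\end{proof}

The following estimate shows that the hypotheses of Proposition~\ref{P:pivot} are usually met.

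\begin{lemma}\label{L:ball}
Let $i\le t\le M$ and define $B$ for the edge $e_i$ of $\hat\G_t$. For every fixed $a\ge1$ we have $\E a^b=O(1)$ and $\E[a^b\one\{B\text{ contains more than one cycle}\}]=O(n^{-2})$.
\end{lemma}
\begin{proof}
Explore the multigraph breadth first from a vertex set $U$. A given edge with a given index is present with probability $\binom n2^{-1}$. At most $M|U|(n-1)$ indexed edges meet $U$, and each brings at most one new vertex. Sum over the possible outcomes level by level. This bounds the expectation of $a$ raised to the number of edges found in $h$ rounds by $a_h^{|U|}$, where $a_0=1$ and $a_{h+1}=\exp(8k^2aa_h)$. The first assertion follows.

If $B$ has more than one cycle, it contains a connected subgraph of bounded size that includes $e_i$ and has one more edge than it has vertices. The expected number of such indexed subgraphs is $O(n^{-2})$. Condition on one of them and explore the remaining edges from its vertex set.
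\end{proof}

\section{The number of colorings}\label{S:entropy}

\begin{proposition}\label{P:entropy}
We have $\dk=\sup\{d:s(d)>-\infty\}$. On each compact subset of $(0,\dk)$ the functions $\Phi_\beta$ are Lipschitz, uniformly in $\beta$. If $2m/n\to d<\dk$, then $n^{-1}\ln Z_k(\G(n,m))\to s(d)$ in probability.
\end{proposition}

The proof rests on a tail bound for a hitting time. For $z>0$ define the valuation
$$T(S)=\min\big(\{t\ge0:|S\cap\cS(\hat\G_t)|\le z2^t\}\cup\{M\}\big),$$
and write $T=T([k]^n)$.

\begin{lemma}\label{L:tail}
Uniformly in $z$, we have $\Var T\le Cn$ and $\pr[T\ge\E T+t]\le\exp(-t^2/(Cn))$ for all $t\ge0$.
\end{lemma}
\begin{proof}
For $i\le M$ define $T_i(S)$ and $T_i$ in the same way with $e_i$ omitted; the other edges keep their indices. Let $D_i=T_i-T\ge0$. We claim that for $1\le x\le M$ and $0\le\lambda\le1/x$,
\begin{equation}\label{eqdelay}
\E[e^{\lambda T_i}\one\{D_i\ge x\}]\le C(x^{-3}+n^{-2})\,\E e^{\lambda T}.
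\end{equation}

Define $W$ and $B$ for the edge $e_i$ of $\hat\G_M$, and condition on $B$ together with the indices of its edges. The other edges are then independent and uniform on $V'$. Define $T^\circ(S)$ and $T^\circ$ using only these outside edges, so that $T_i\le T^\circ$. We first show that
\begin{equation}\label{eqout}
\E[e^{\lambda T^\circ}\mid B]\le C^b\,\E e^{\lambda T}.
\end{equation}
If $|W|>n/4$, this follows from $T^\circ\le M$. Otherwise, an independent copy of $\hat\G_M$ avoids the set $W$ with probability at least $e^{-16k^2|W|}$. Given this event, couple its first $M-b$ edges with the outside edges. Its hitting time is then at least $T^\circ-b$, which gives~\eqref{eqout}.

By~\eqref{eqout} and Lemma~\ref{L:ball}, $\E e^{\lambda T_i}\le C\E e^{\lambda T}$. This proves~\eqref{eqdelay} for bounded $x$. For the same reason, the cases in which $b>x^{1/40}$ or $B$ has more than one cycle contribute at most the right side of~\eqref{eqdelay}.

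In the remaining case let $B_t$ be the set of edges in $B\setminus\{e_i\}$ of index at most $t$. Then
$$T_i(S)=\max_{0\le t<M}\min\{t+1,T^\circ(S\cap\cS(B_t))\},$$
which has the form~\eqref{eqFpi}. Permuting $V'$ changes neither the law of the outside edges nor the number $T^\circ$. So we may fix the outside edges and apply a random permutation to $B$. Since $T_i(\cS(e_i))\le T$, the event $D_i\ge x$ implies $T_i(\cS(e_i))\le T_i-x$. By Proposition~\ref{P:pivot}, \eqref{eqout} and Lemma~\ref{L:ball}, the outcomes in which $T_i(\cdot)$ is not $x$-fragile contribute at most $Cx^{-3}\E e^{\lambda T}$.

To treat the fragile outcomes, drop the conditioning and let $J=\lfloor x^{1/4}\rfloor$. Let $\theta$ be the first time $t$ at which $J$ fresh random edges would, with probability at least $1/2$, leave $\hat\G_t-e_i$ with at most $z2^t$ colorings; cap $\theta$ at $M$. This is a stopping time and $\theta\le T_i$. If $T_i(\cdot)$ is $x$-fragile, then $T_i-\theta\ge x/4$. The defining property persists after time $\theta$, and any $J+1$ steps supply at least $J$ fresh edges. So, given the past at time $\theta$, we have $T_i-\theta>j(J+1)$ with probability at most $2^{-j}$. Since $\lambda(J+1)$ is small for large $x$, the fragile outcomes contribute at most $C\exp(-x^{3/4}/C)\E e^{\lambda T_i}$. This proves~\eqref{eqdelay}.

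Taking $\lambda=0$ gives $\E D_i^2\le C$. The variance bound now follows from the Efron--Stein inequality. For $0<\lambda\le1$, the modified logarithmic Sobolev inequality~\cite[Theorem~6.6]{BLM} gives
$$\lambda\E[Te^{\lambda T}]-\E e^{\lambda T}\ln\E e^{\lambda T}\le\sum_{i\le M}\E\big[e^{\lambda T}(e^{\lambda D_i}-\lambda D_i-1)\big]\le\sum_{i\le M}\E\big[e^{\lambda T_i}\min\{1,\lambda D_i\}^2\big].$$
Moreover, $\min\{1,\lambda D_i\}^2\le8\lambda^2\sum_{1\le x\le\min\{1/\lambda,M\}}x\one\{D_i\ge x\}$, where $x$ ranges over integers. By~\eqref{eqdelay}, the right side above is at most $Cn\lambda^2\E e^{\lambda T}$. Thus the derivative of $\lambda^{-1}\ln\E e^{\lambda T}$ is at most $Cn$, and $\ln\E e^{\lambda(T-\E T)}\le Cn\lambda^2$. Since $T\le M$, Markov's inequality gives the tail bound.
\end{proof}

\begin{lemma}\label{L:lip}
Let $\beta<\infty$, $\alpha,\delta\in(0,1)$ and $\eps=\alpha\delta/e^2$. Then $\Phi_\beta(d+\eps)\ge(1-\delta)\Phi_\beta(d)+\delta\Phi_\beta(d+\alpha)$.
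\end{lemma}
\begin{proof}
Write the random graph of average degree $d+\eps$ as $G\cup H$, with independent parts of average degrees $d$ and $\eps$. A random graph on $N$ vertices of average degree $a<1$ consists w.h.p., up to $o(N)$ edges, of small trees. A given tree with $j$ edges and $g$ automorphisms occurs as a component $(1+o(1))Na^je^{-a(j+1)}/g$ times~\cite{ER}. For $j\ge1$ we have $\eps^je^{-\eps(j+1)}<\delta\alpha^je^{-\alpha(j+1)}$. Hence, after deleting $o(n)$ edges and relabeling, $H$ is w.h.p.\ contained in a random graph $H'$ of average degree $\alpha$ on $V_1=[\lfloor\delta n\rfloor]$.

The law of $G$ is invariant under relabeling, so $\E\ln Z_\beta(G\cup H)\ge\E\ln Z_\beta(G\cup H')-o(n)$. Now apply Lemma~\ref{L:interp} to the edges of $G$, with the uniform distributions on $V_1$ and on $[n]\setminus V_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:entropy}]
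Suppose that $s=s(d)>-\infty$. Let $d'<d$ and $\eps>0$. For a small $\delta>0$ let $j=\lfloor\delta n\rfloor$. Then $\binom mj\le e^{hn}$, where $h=h(\delta)\to0$ as $\delta\to0$. Choose $\beta$ so large that $k^ne^{-\beta\delta n}\le\frac12e^{n(s-\eps)}$. W.h.p.\ $Z_\beta(\hat\G_m)\ge e^{n(s-\eps)}$, and then at least $\frac12e^{n(s-\eps)}$ maps have at most $j$ monochromatic edges. So some set of $j$ edges can be deleted to leave more than $e^{n(s-\eps-2h)}$ colorings. By exchangeability,
$$\pr[Z_k(\hat\G_{m-j})>e^{n(s-\eps-2h)}]\ge e^{-2hn}.$$
For small $h$, \eqref{eqfirst} forces $m-j<M$. Choose $z$ with $z2^{m-j}=e^{n(s-\eps-2h)}$. Then $\pr[T>m-j]\ge e^{-2hn}$, and the tail bound of Lemma~\ref{L:tail} gives $\E T\ge m-j-C\sqrt h\,n$. By the variance bound, w.h.p.\ $T>m'=m-j-\lceil2C\sqrt h\,n\rceil$, that is, $Z_k(\hat\G_{m'})>z2^{m'}$. Taking $\delta$ small, we conclude that
\begin{equation}\label{eqlower}
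Z_k(\G(n,\lceil d'n/2\rceil))\ge e^{n(s(d)-2\eps)}\qquad\text{w.h.p.}
\end{equation}
Thus $s(d)>-\infty$ implies $d\le\dk$. Conversely, if $d<\dk$, then $Z_\beta\ge Z_k\ge1$ w.h.p., so $s(d)\ge0$. This proves the first assertion.

If $d+\alpha<\dk$, then $\Phi_\beta(d+\alpha)\ge0$ and $\Phi_\beta(d)\le\ln k$. So Lemma~\ref{L:lip} gives $0\le\Phi_\beta(d)-\Phi_\beta(d+\eps)\le e^2\eps\ln k/\alpha$ for small $\eps$. This proves the second assertion, and it shows that $s$ is continuous on $(0,\dk)$. The third assertion follows from this continuity, \eqref{eqlower} and $Z_k\le Z_\beta$.
\end{proof}

\section{The local limit}\label{S:local}

Let $\beta\in(0,\infty]$ and $\Phi_\beta(d)>-\infty$. A sequence of models $(\G(n,m),\beta_n)$, where $n\to\infty$ possibly along a subsequence, is \emph{admissible for $(d,\beta)$} if
$$2m/n\to d,\qquad\beta_n\to\beta,\qquad n^{-1}\ln Z_{\beta_n}(\G(n,m))\to\Phi_\beta(d)\quad\text{in probability}.$$
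We allow $m$ to be random, so that binomial random graphs are included. If $\beta<\infty$, the third condition follows from the first two. If $\beta=\infty$, we obtain an admissible sequence by letting $\beta_n\to\infty$ slowly. If $d<\dk$, Proposition~\ref{P:entropy} shows that $\beta_n=\infty$ is admissible too.

A \emph{gadget} is a finite tree $\gamma$ in which some leaves, but not all vertices, are declared \emph{terminals}. A \emph{copy} of $\gamma$ in $G$ is an injective homomorphism $\iota:\gamma\to G$ such that the images of the non-terminals lie on no further edges. The number of copies in $\G$, divided by $n$, converges in $L^1$ to a positive constant.

\begin{proposition}\label{P:local}
For every gadget $\gamma$ there is a distribution $\nu_\gamma$ on $[k]^{V(\gamma)}$, depending only on $(d,\beta)$, such that along every admissible sequence the empirical distribution of $\SIGMA\circ\iota$ over the copies $\iota$ converges to $\nu_\gamma$ in probability.
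\end{proposition}

Fix $\gamma$ and $\tau\in[k]^{V(\gamma)}$. For a small $p>0$, \emph{mark} a uniformly random set of $\lfloor pn\rfloor$ vertices. Let $\G_0$ be the spanning subgraph formed by the edges with a marked end. Let $O(\sigma)$ count the copies $\iota$ with $\sigma\circ\iota=\tau$ whose image is a component of $\G_0$ in which exactly the non-terminals are marked. Then $O$ is a sum over the components of $\G_0$, each contributing at most $A=|V(\gamma)|!$. One edge changes $O$ by at most $2A$. For $\beta<\infty$ and $\theta\in\RR$ let
$$a_n(\theta)=\frac1n\E\ln\big(Z_\beta(\G)\bck{e^{\theta O(\SIGMA)}}\big),\qquad U_\beta(\theta)=\limsup_{n\to\infty}a_n(\theta).$$
The function $U_\beta$ is convex and $A$-Lipschitz in $\theta$, it is continuous and non-increasing in $\beta$, and $U_\beta(0)=\Phi_\beta(d)$.

\begin{lemma}\label{L:semi}
If $p$ is small enough in terms of $d$, then $U_\beta(\theta)+U_\beta(-\theta)\le2U_\beta(0)+A^2\theta^2$ for all $\theta$ and all $\beta<\infty$.
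\end{lemma}
\begin{proof}
Take $n_2$ independent marked random graphs on $n_1$ vertices with parameter $\theta$, and $n_1$ of them on $n_2$ vertices with parameter $-\theta$. Their disjoint union has $N=2n_1n_2$ vertices and expected log partition function $N(a_{n_1}(\theta)+a_{n_2}(-\theta))/2$. We let $n_1,n_2\to\infty$ along sequences that attain the two upper limits.

Call an edge \emph{free} if it has no marked end. Given the marks and the graphs $\G_0$, the free edges are uniform on the unmarked vertices of their blocks. Their number in each block is proportional to its size, up to a relative error $o(1)$ in $L^1$. By Lemma~\ref{L:interp}, the expectation decreases by at most $o(N)$ if we redraw all free edges uniformly from the set of all unmarked vertices.

The graph $\G_0$ is locally a two-type branching process whose mean matrix has spectral radius $O(\sqrt p)$. So it is subcritical. Hence the number of its components of each marked isomorphism type, divided by the number of vertices, converges in $L^1$, and large components carry a vanishing share of the vertices and edges. In our union, asymptotically half of the components of each type carry each of the two parameters. Therefore, after changing $o(N)$ vertices, edges and parameters, we obtain the marked random graph on $N$ vertices in which each component of $\G_0$ has an independent uniform parameter $\pm\theta$. By Jensen's inequality over these signs and $\cosh t\le e^{t^2/2}$, its expected log partition function is at most $N\Phi_\beta(d)+NA^2\theta^2/2+o(N)$.
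\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:local}]
Put $U_\infty=\lim_{\beta\to\infty}U_\beta$. Convexity and Lemma~\ref{L:semi} pass to this limit. So $U_\beta$ is differentiable at $0$, whether or not $\beta$ is finite.

Along an admissible sequence, $Z_{\beta_n}\bck{e^{\theta O}}$ is eventually at most the corresponding sum at any fixed $\beta'<\beta$. By Azuma's inequality the latter is at most $\exp(nU_{\beta'}(\theta)+o(n))$ w.h.p. Letting $\beta'\uparrow\beta$ and using admissibility, we get
$$n^{-1}\ln\bck{e^{\theta O(\SIGMA)}}\le U_\beta(\theta)-U_\beta(0)+o(1)\qquad\text{w.h.p.}$$
Markov's inequality, with small $\theta$ of either sign, shows that $O(\SIGMA)/n\to U_\beta'(0)$ in probability.

It remains to remove the marks, which are independent of $(\G,\SIGMA)$. Let $i$ be the number of non-terminals, and let $N_\tau$ be the number of copies with $\SIGMA\circ\iota=\tau$. Such a copy is counted by $O$ with probability $p^i(1-p)^{j(\iota)}+o(1)$, where $j(\iota)$ counts its terminals and their other neighbors. W.h.p.\ $\sum_\iota j(\iota)\le c\,n$ for some $c=c(\gamma,d)$. So Chebyshev's inequality gives $|p^{-i}O(\SIGMA)-N_\tau|\le(cp+o(1))n$ w.h.p. Letting $p\to0$, we see that $N_\tau/n$ converges in probability to a constant determined by $(d,\beta)$.
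\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:local}]
Apply Proposition~\ref{P:local} with $\beta_n=\infty$ to the rooted trees of depth at most $\omega$, where $\omega\geq1$ and the terminals are the vertices at depth $\omega$. The uncolored graph converges locally to $\boldsymbol T$. So the limits form a consistent family of probability distributions on colored balls, and this family defines the law of $(\boldsymbol T,\boldsymbol\tau)$.
\end{proof}

The limits $\nu_\gamma$ are deterministic, hence invariant under permutations of the colors. Summing over stars, we find that along every admissible sequence $\SIGMA$ is w.h.p.\ \emph{balanced}: all its color classes have size $(1/k+o(1))n$.

\section{The Ghirlanda--Guerra identities}\label{S:GG}

\noindent{\em In this section all limits are taken along an admissible sequence for $(d,\beta)$. A number is called canonical if it does not depend on the choice of this sequence. The letter $f$ denotes a continuous function of the overlap matrices of $\SIGMA_1,\ldots,\SIGMA_l$.}

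\medskip\noindent
Define the $k\times k$ matrix $Q(\sigma,\tau)$ by
$$Q(\sigma,\tau)_{ij}=\frac kn\sum_{v:\tau(v)=j}K(i,\sigma(v)).$$
It lies in the compact set $\cQ$ of matrices with zero column sums and entries in $[-k^2,k^2]$. For balanced $\tau$ its entries are $k^2\rho_{ij}-1+o(1)$. Write $Q_a=Q(\SIGMA_a,\SIGMA_1)$. Call a continuous function $g:\cQ\to\mathbb C$ \emph{good} if $\E\bck{g(Q_2)}$ has a canonical limit and, for all $l$ and $f$,
\begin{equation}\label{eqgood}
l\,\E\bck{fg(Q_{l+1})}-\E\bck f\,\E\bck{g(Q_2)}-\sum_{a=2}^l\E\bck{fg(Q_a)}\longrightarrow0.
\end{equation}
The good functions form a closed linear subspace of $C(\cQ)$ that contains the constants.

\begin{proposition}\label{P:GG}
Every continuous function on $\cQ$ that is invariant under permutations of the rows is good.
\end{proposition}

We begin by describing the Gibbs measure on a random copy of a gadget.

\begin{lemma}\label{L:attach}
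Let $\gamma$ be a disjoint union of gadgets, with $i$ non-terminals and $j$ edges in total. Let $\iota$ be a uniformly random copy of $\gamma$ in $\G$. Up to relabeling and an error $o(1)$ in total variation, $(\G,\iota)$ arises from $\G'=\G(n-i,m-j)$ by attaching $\gamma$ with its terminals at independent uniform vertices. Moreover, the joint law of finitely many replicas at finitely many random vertices, together with their overlap matrices, is asymptotically the same for $\G'$ as for $\G$.
\end{lemma}
\begin{proof}
Attaching $\gamma$ at distinct random vertices produces the uniform distribution on pairs consisting of a graph and a copy. Its first marginal is the law of $\G$ biased by the number of copies, and this number is concentrated in $L^1$. This proves the first assertion. Applied to isolated vertices and isolated edges, it shows that $\G$ and $\G'$ can be coupled to agree w.h.p.\ up to boundedly many such components. The second assertion follows.
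\end{proof}

Let $I=(-1/(k-1),1)$. A \emph{probe} is a finite forest with $r$ distinguished leaves, at least one in each component, and a weight $\eps_e\in I$ on each edge. For $\tau\in[k]^r$ put
$$\psi(\tau)=\sum_\xi\prod_{e=xx'}\big(1+\eps_eK(\xi(x),\xi(x'))\big)>0,$$
where $\xi$ ranges over the maps from the vertices to $[k]$ that equal $\tau$ on the distinguished leaves. Let $y=(y_1,\ldots,y_r)$ be independent uniform vertices of $\G$.

\begin{lemma}\label{L:probe}
For every probe and every $\tau$ there is a canonical number $\nu(\tau)$ such that for all $l$ and $f$,
\begin{equation}\label{eqprobe}
\E\frac{\bck{f\,\one\{\SIGMA_1(y)=\tau\}\prod_{a\le l}\psi(\SIGMA_a(y))}}{\bck{\psi(\SIGMA(y))}^l}=\nu(\tau)\,\E\bck f+o(1).
\end{equation}
The number $\nu(\tau)$ is the product of the corresponding numbers for the components of the probe.
\end{lemma}
\begin{proof}
The Potts weight of an edge is proportional to $1+\lambda K$, where $\lambda=-\kappa/(k-\kappa)$ and $0<|\lambda|\le1/(k-1)<1$. Summing out the inner vertices of a path of length $\ell$ gives a weight proportional to $1+\lambda^\ell K$. Write $\lambda_n\to\lambda$ for the value at $\beta_n$.

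Suppose first that $\eps_e=\lambda_n^{\ell_e}$ with integers $\ell_e\ge2$. Replace each edge $e$ by a path of length $\ell_e$. This gives a union $\gamma$ of gadgets whose terminals are the distinguished leaves. Attaching $\gamma$ at $y$ reweights the Gibbs measure by $\psi(\sigma(y))$. By Lemma~\ref{L:attach}, the left side of~\eqref{eqprobe} equals
$$\E\bck{f\,\one\{\SIGMA_1\circ\iota=\tau\text{ on the terminals}\}}+o(1)$$
for a random copy $\iota$ of $\gamma$ in $\G$. Averaging over $\iota$ first and using Proposition~\ref{P:local}, we obtain~\eqref{eqprobe} and the product formula.

For general weights, the left side of~\eqref{eqprobe} is holomorphic in $(\eps_e)$ on a connected complex neighborhood of the real parameter domain on which $\operatorname{Re}\psi>0$. It is locally bounded there, uniformly in $n$. By Montel's theorem, every subsequence has a further subsequence along which $\E\bck f\to c$ and the left sides for $f$ and for $l=f=1$ converge locally uniformly, say to $\nu_f$ and $\nu$. Whenever all weights lie in $\{\lambda^\ell:\ell\ge2\}$, we have $\nu_f=c\nu$, and $\nu$ is canonical and multiplicative. This set accumulates at $0$. The identity theorem, applied to one variable at a time, extends all three properties to all weights.
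\end{proof}

Let $H$ be a finite forest with edge weights $\eps_e\in I$ and a vector $t_x\in\RR^k$ at each vertex. Its \emph{forest function} is
$$\Psi(Q)=k^{-|V(H)|}\sum_{\xi:V(H)\to[k]}\ \prod_{e=xx'}\big(1+\eps_eK(\xi(x),\xi(x'))\big)\prod_x\exp\big((Qt_x)(\xi(x))\big).$$
We have $\Psi>0$ and $\Psi(0)=1$. Disjoint unions of forests correspond to products of forest functions.

\begin{lemma}\label{L:forest}
The logarithm of every forest function is good.
\end{lemma}
\begin{proof}
Let $N$ be large. For every vertex $x$ and every color $j$, attach $N$ distinguished leaves to $x$ by edges of weight $t_x(j)/N$, and let $\tau$ give them color $j$. Normalize the function $\psi$ of this probe by $k^{-|V(H)|}$. It is then bounded above and away from zero, uniformly in $N$.

Since $\SIGMA_1$ is balanced, the event $\SIGMA_1(y)=\tau$ has conditional probability $k^{-r}+o(1)$. Given this event, the $y_i$ are independent and uniform in prescribed color classes of $\SIGMA_1$. By the law of large numbers, $\psi(\sigma(y))$ then differs from $\Psi(Q(\sigma,\SIGMA_1))$ by $O(N^{-1/2})+o(1)$ in $L^1$, uniformly in $\sigma$. Divide~\eqref{eqprobe} by $k^{-r}\psi(\tau)$, and let first $n$ and then $N$ tend to infinity. We obtain a canonical number $c_\Psi$ such that
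\begin{equation}\label{eqinv}
\E\bck{\frac{f\prod_{a=2}^l\Psi(Q_a)}{\big(\sum_\sigma\mu(\sigma)\Psi(Q(\sigma,\SIGMA_1))\big)^l}}=c_\Psi\,\E\bck f+o(1).
\end{equation}
As in the previous proof, Montel's theorem extends this to complex vectors $t_x$ near zero.

For small $z\in\mathbb C$ write $\ln\Psi(zQ)=\sum_{j\ge1}z^jg_j(Q)$. Fix $j$ and let $\varpi$ be a primitive $j$th root of unity. Then~\eqref{eqinv} applies to
$$\prod_{i=1}^j\Psi(\varpi^izQ)=1+jz^jg_j(Q)+O(|z|^{2j}).$$
The case $l=f=1$ shows that its canonical constant is $1-jz^j\E\bck{g_j(Q_2)}+O(|z|^{2j})+o(1)$. Substitute this into the general case and divide by $jz^j$. Letting $n\to\infty$ and then $z\to0$, we find that $g_j$ is good.

Finally, $z\mapsto\ln\Psi(z\,\cdot)$ is a real analytic map from $\RR$ to $C(\cQ)$. Its image in the quotient by the good functions vanishes near $z=0$. Hence it vanishes at $z=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:GG}]
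For $h\in\RR^k$ write $\av h=k^{-1}\sum_ch(c)$. Products and exponentials of vectors are taken entrywise. For a rooted tree let $\Psi_c$ be $k$ times the part of its forest function in which the root has color $c$. Let $\cH$ be the closure in $C(\cQ,\RR^k)$ of the set of all functions $(\ln\Psi_c)_{c\in[k]}$, each centered to have average zero. It contains the maps $Q\mapsto Qt$.

Gluing two trees at their roots shows that $\cH$ is closed under addition. By Lemma~\ref{L:forest}, it also shows that
\begin{equation}\label{eqglue}
\ln\av e^{h+h'}-\ln\av e^h-\ln\av e^{h'}\quad\text{is good for all }h,h'\in\cH.
\end{equation}
Put $p(h)=e^h/\av e^h-1$. Join $N$ copies of a tree to a new root by edges of weight $t/N$, and let $N\to\infty$. This shows that $t\,p(h)\in\cH$ for all $h\in\cH$ and $t\in\RR$. Therefore $\cH_0=\{h:\RR h\subset\cH\}$ is a closed linear space that contains all $Qt$ and is mapped into itself by $p$.

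Let $h_1,h_2,h_3\in\cH_0$. The mixed derivatives of $p(z_1h_1+z_2h_2+z_3h_3)$ at zero lie in $\cH_0$. Those of orders two and three are
$$h_1\circ h_2:=h_1h_2-\av(h_1h_2)\qquad\text{and}\qquad h_1h_2h_3-\av(h_1h_2h_3)-a_1-a_2-a_3,$$
where $a_3=\av(h_1h_2)h_3$ and $a_1,a_2$ are defined symmetrically. On the other hand,
$$(h_1\circ h_2)\circ h_3=h_1h_2h_3-\av(h_1h_2h_3)-a_3.$$
Hence $a_1+a_2\in\cH_0$. By symmetry all three such sums lie in $\cH_0$, and so $a_3\in\cH_0$.

Let $\mathcal A$ be the span of $1$ and the functions $\av(hh')$ with $h,h'\in\cH_0$. Its elements are good, as we see by differentiating~\eqref{eqglue}. We have just shown that $\mathcal A\cH_0\subset\cH_0$. So $\mathcal A$ is an algebra, and $\mathcal A+\cH_0$ is closed under entrywise products. In particular, $\mathcal A$ contains $\av((Qt_1)\cdots(Qt_j))$ for all $j$ and all $t_1,\ldots,t_j$. These are the moments of the empirical distribution of the rows of $Q$, so they separate the orbits under row permutations. The Stone--Weierstrass theorem completes the proof.
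\end{proof}

\begin{corollary}\label{C:conv}
The array $(R(\SIGMA_a,\SIGMA_b))$ converges in distribution to an ultrametric array that satisfies~\eqref{eqGG} and whose law depends only on $(d,\beta)$.
\end{corollary}
\begin{proof}
For balanced $\sigma,\tau$ we have, up to $o(1)$,
\begin{equation}\label{eqR}
(k-1)R(\sigma,\tau)=k^{-2}\sum_{i,j}Q(\sigma,\tau)_{ij}^2=n^{-2}\sum_{u,v}K(\sigma(u),\sigma(v))K(\tau(u),\tau(v)).
\end{equation}
So every subsequential limit is exchangeable and positive semidefinite, with ones on the diagonal. By Proposition~\ref{P:GG} it satisfies~\eqref{eqGG} with a canonical $\zeta$. Now apply Theorem~\ref{T:Pan}.
\end{proof}

\section{Beyond the condensation threshold}\label{S:cond}

For independent uniform vertices $u,v$ let $X=\bck{\one\{\SIGMA(u)=\SIGMA(v)\}}$. Lemma~\ref{L:probe}, applied to a single edge, shows that $\E[X/(1+\eps(kX-1))]$ has a canonical limit for all $\eps\in I$. The Taylor coefficients in $\eps$ determine the moments of $X$. So along admissible sequences the law of $X$ converges to a limit $\pi_{d,\beta}$. By balance and~\eqref{eqR},
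\begin{equation}\label{eqmoments}
\int X\,d\pi_{d,\beta}=\frac1k,\qquad\int(kX-1)^2\,d\pi_{d,\beta}=(k-1)\lim\E\bck{R(\SIGMA_1,\SIGMA_2)}.
\end{equation}
A diagonal sequence gives the following continuity property, for finite $\beta_j$:
\begin{equation}\label{eqcont}
\text{if $(d_j,\beta_j)\to(d,\beta)$ and $\Phi_{\beta_j}(d_j)\to\Phi_\beta(d)>-\infty$, then $\pi_{d_j,\beta_j}\to\pi_{d,\beta}$.}
\end{equation}

Adding the edge $uv$ lowers $\ln Z_\beta$ by its \emph{cost} $Y=-\ln(1-\kappa X)$. Define
$$\Lambda_\beta(d)=\int Y\,d\pi_{d,\beta},\qquad g_\beta(d)=\Lambda_\beta(d)+\ln(1-\kappa/k),\qquad\Delta_\beta(d)=\ln k+\frac d2\ln(1-\kappa/k)-\Phi_\beta(d).$$
By Jensen's inequality $g_\beta(d)\ge0$, with equality if and only if $\pi_{d,\beta}=\delta_{1/k}$. For $\beta<\infty$ the cost is bounded, so $\Lambda_\beta$ is continuous. Adding edges one at a time then gives
\begin{equation}\label{eqderiv}
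\Phi_\beta'(d)=-\tfrac12\Lambda_\beta(d),\qquad\Delta_\beta(d)=\tfrac12\int_0^dg_\beta(t)\,dt\qquad(\beta<\infty).
\end{equation}
The key step is that the cost remains uniformly integrable as $\beta\to\infty$, provided that its mean stays bounded.

\begin{proposition}\label{P:UI}
For $d\le5k^2$, $1\le\beta<\infty$ and $x\ge1$ we have $\pi_{d,\beta}(Y>2x)\le C(1+\Lambda_\beta(d)^{12})x^{-3}$.
\end{proposition}
\begin{proof}
Since $Y\le\beta$, we may assume that $x$ is large and $x\le\beta$. Define $W$ and $B$ for the edge $e=uv$ of $\G+e$, and let $\G^\circ$ consist of the edges that avoid $W$. Expand the weight of each edge of $B\setminus\{e\}$ as $(1-\kappa)+\kappa\one\{\text{its ends differ}\}$. This gives
$$Z_\beta(\G,S)=\sum_{A\subset B\setminus\{e\}}\kappa^{|A|}(1-\kappa)^{b-1-|A|}Z_\beta(\G^\circ,S\cap\cS(A)).$$
Let $F(S)$ be the binary logarithm of the largest summand. It has the form~\eqref{eqFpi}, and $F(S)\le\log_2Z_\beta(\G,S)\le F(S)+b$. Given $B$, the law of $\G^\circ$ is invariant under permutations of $V'$. If $Y>2x$ and $b\le x^{1/40}$, then $F(\cS(e))\le F([k]^n)-x$. So Proposition~\ref{P:pivot} and Lemma~\ref{L:ball} give
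$$\pr[Y>2x]\le Cx^{-3}+\pr[\mathcal F]+o(1).$$
Here $\mathcal F$ is the event that a set $E$ of $J=\lfloor x^{1/4}\rfloor$ random edges has $\mu(\cS(E))\le2^{-x/5}$ with conditional probability at least $1/2$ given $\G$.

Add twelve independent batches of $J$ random edges to $\G$, all at inverse temperature $\sqrt x$, and sample from the new Gibbs measure. Its density with respect to $\mu$ is at most $\exp(12x^{3/4})$. Thus, given $\mathcal F$, every batch contains a monochromatic edge with probability at least $2^{-13}$.

By the product formula in Lemma~\ref{L:probe}, the added edges are asymptotically independently monochromatic, each with probability $p(\sqrt x)$, where
$$p(t)=\int\frac{e^{-t}X}{1-X+e^{-t}X}\,d\pi_{d,\beta}.$$
This function is non-increasing and $\int_0^\beta p(t)\,dt=\Lambda_\beta(d)$. So $p(\sqrt x)\le\Lambda_\beta(d)/\sqrt x$. Hence $\pr[\mathcal F]\le2^{13}(Jp(\sqrt x))^{12}+o(1)\le2^{13}\Lambda_\beta(d)^{12}x^{-3}+o(1)$.
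\end{proof}

Combining Proposition~\ref{P:UI} with~\eqref{eqcont}, we obtain the following.

\begin{corollary}\label{C:UI}
Suppose that $d_j\to d$, that $\beta_j\to\infty$ through finite values, that $\Phi_{\beta_j}(d_j)\to s(d)>-\infty$, and that $\Lambda_{\beta_j}(d_j)$ is bounded. Then $\Lambda_{\beta_j}(d_j)\to\Lambda_\infty(d)$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{T:entropy}]
The convergence is part of Proposition~\ref{P:entropy}. By that proposition and~\eqref{eqderiv}, the hypotheses of Corollary~\ref{C:UI} hold for all $d_j\to d\in(0,\dk)$ and $\beta_j\to\infty$. So the continuous functions $\Phi_\beta'$ converge locally uniformly, and their limit is $s'$.
\end{proof}

\begin{lemma}\label{L:below}
Let $d\le\dc$. Then $\Delta_\infty(d)=0$ and $\pi_{d,\infty}=\delta_{1/k}$. Moreover, there are $d_\beta\to d$ such that $\Phi_\beta(d_\beta)\to s(d)$ and $\Lambda_\beta(d_\beta)\to\ln\frac k{k-1}$ as $\beta\to\infty$.
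\end{lemma}
\begin{proof}
For $d<\dc$, \eqref{eqdc} and $Z_k\le Z_\beta$ give $\Phi_\beta(d)\ge\ln k+\frac d2\ln(1-1/k)$. By continuity this also holds at $\dc$. Since $\Delta_\beta\ge0$, it follows that $\Delta_\beta(d)\to0$. By~\eqref{eqderiv} there are $d_\beta\le d$ with $d_\beta\to d$ and $g_\beta(d_\beta)\to0$, and they satisfy $0\le\Delta_\beta(d_\beta)\le\Delta_\beta(d)$. Corollary~\ref{C:UI} now yields $g_\infty(d)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:gap}]
Let $d=\dc$ and take $d_\beta$ from Lemma~\ref{L:below}. Since $s(d)>-\infty$, we have $d\le\dk$. Suppose that $d=\dk$. By Proposition~\ref{P:entropy}, $\Phi_\beta(d+\eps)\to-\infty$ as $\beta\to\infty$ for every $\eps>0$. For large $\beta$ we have $\Lambda_\beta(d_\beta)<1$. So by~\eqref{eqderiv} there is a first point $d_\beta'>d_\beta$ with $\Lambda_\beta(d'_\beta)=1$, and $d_\beta'\to d$. Moreover,
$$0\le\Phi_\beta(d_\beta)-\Phi_\beta(d_\beta')\le(d_\beta'-d_\beta)/2,$$
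so $\Phi_\beta(d_\beta')\to s(d)$. Corollary~\ref{C:UI}, applied to $d'_\beta$, gives $\Lambda_\infty(d)=1$. But $\pi_{d,\infty}=\delta_{1/k}$, so $\Lambda_\infty(d)=\ln\frac k{k-1}<1$. This is a contradiction.
\end{proof}

\section{Replica symmetry breaking}\label{S:RSB}

\noindent{\em In this section $d<\dk$, $D\sim\Po(d)$, and $\zeta_d$ is the limiting law of $R(\SIGMA_1,\SIGMA_2)$ for $(d,\infty)$.}

\subsection{The overlap does not vanish}
Let $\chi(j)=\pr[D>j]/\pr[D=j]$. Then $\chi\le e^d$ and $\E\chi(D)=d$. The next lemma is a form of the Aizenman--Sims--Starr bound~\cite{ASS}.

\begin{lemma}\label{L:ASS}
Let $\beta<\infty$, and let $Y$ be the cost of a random pair $u,v$ in the binomial random graph $G(n,d/n)$. Then
$$\Phi_\beta(d)\ge\ln k+\frac d2\Lambda_\beta(d)-\limsup_{n\to\infty}\E[\chi(\deg u)Y].$$
\end{lemma}
\begin{proof}
With $a_n=\E\ln Z_\beta(G(n,d/n))$ we have $\Phi_\beta(d)\ge\liminf(a_n-a_{n-1})$. Let $G'$ be $G(n,d/n)$ without the vertex $u$. We obtain $G(n-1,d/(n-1))$ from $G'$ by adding on average $d/2+o(1)$ random edges, each of expected cost $\Lambda_\beta(d)+o(1)$. We obtain $G(n,d/n)$ by adding $u$, which gains $\ln k$, and then adding its edges one at a time. The $(j+1)$st edge is present with probability $\pr[D>j]+o(1)$, and its expected cost is $\E[Y\mid\deg u=j]+o(1)$.
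\end{proof}

\begin{corollary}\label{C:nonzero}
If $d>\dc$, then $\zeta_d\ne\delta_0$.
\end{corollary}
\begin{proof}
By balance and Jensen's inequality, $\E[Y\mid\deg u=j]+\ln(1-\kappa/k)\ge-o(1)$ for each $j$. Hence $\E[\chi(\deg u)Y]\le-d\ln(1-\kappa/k)+e^dg_\beta(d)+o(1)$, and Lemma~\ref{L:ASS} gives $\Delta_\beta(d)\le e^dg_\beta(d)$. By Corollary~\ref{C:UI} this inequality extends to $\beta=\infty$.

By~\eqref{eqdc} and Theorem~\ref{T:entropy}, $\Delta_\infty(d')>0$ for some $d'<d$. By~\eqref{eqderiv}, $\Delta_\infty$ is non-decreasing. So $g_\infty(d)>0$, and the assertion follows from~\eqref{eqmoments}.
\end{proof}

\subsection{No single cluster dominates}

\begin{proposition}\label{P:RSB}
For every $q>0$ we have $\zeta_d\ne\delta_q$.
\end{proposition}

Assume for contradiction that $\zeta_d=\delta_q$. Let $\beta_j\to\infty$, and choose $n_j$ growing fast enough that the models $(G(n_j,d/n_j),\beta_j)$ are admissible for $(d,\infty)$. By Proposition~\ref{P:UI} and Lemma~\ref{L:ASS} we can also arrange that, along this sequence,
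\begin{equation}\label{eqdiag}
\E Y^{5/2}=O(1),\qquad s(d)\ge\ln k+\frac d2\E Y-\E[\chi(\deg u)Y]-o(1).
\end{equation}
Let $\Sigma$ be the simplex of probability vectors on $[k]$, and let $\bar\eta$ be its center.

\begin{lemma}\label{L:orbit}
There are a subsequence and a random distribution $P$ on $\Sigma$, with $P\ne\delta_{\bar\eta}$ almost surely, such that the following holds. The marginal of $\mu$ on $r$ random vertices converges in distribution to $\eta_1\otimes\dots\otimes\eta_r$ averaged over the permutations of the colors, where the $\eta_i$ are i.i.d.\ with law $P$.
\end{lemma}
\begin{proof}
Pass to a subsequence along which the array of colors of the replicas at independent random vertices converges in distribution. By the Aldous--Hoover theorem (see~\cite[Section~3.2]{PPotts}), the limit is described by a random measure $\cG$ on measurable maps $p=(p_c)_{c\in[k]}:[0,1]\to\Sigma$. Replicas are i.i.d.\ samples $p^a$ from $\cG$, vertices are uniform points $t\in[0,1]$, and colors are drawn independently from $p^a(t)$. The overlap matrix of $p^1$ and $p^2$ has entries $\int p^1_ip^2_j$.

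Let $K_p(t,t')=k\sum_c(p_c(t)-1/k)(p_c(t')-1/k)$. By~\eqref{eqR}, the $L^2$ inner product of $K_{p^1}$ and $K_{p^2}$ is almost surely $(k-1)q$. If two i.i.d.\ vectors have a constant inner product, their covariance operator vanishes. So, given $\cG$, the kernel $K_p$ is constant and non-zero. Its range is the span of the functions $p_c-1/k$. Hence $\cG$ is supported on a compact subset of a finite-dimensional space.

Put $\phi(p)=(2^{-j/2}\sum_cp_c^{\otimes j})_{j\ge1}$. The inner product of $\phi(p^1)$ and $\phi(p^2)$ is $\sum_j2^{-j}\sum_{c,c'}\rho_{cc'}^j$. By Proposition~\ref{P:GG}, the array of these inner products satisfies~\eqref{eqGG}. Suppose that its off-diagonal entries are not constant. By Theorem~\ref{T:Pan} and the remark after it, infinitely many of the $\phi(p^a)$ then have pairwise distances bounded away from zero. This contradicts compactness. So $\phi(p)$ is constant given $\cG$.

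The vector $\phi(p)$ determines the multiset $\{p_c:c\in[k]\}$. Therefore $\cG$ lives on a single orbit under permutations of the colors, and by symmetry it is uniform there. Let $P$ be the law of $p(t)$ for a sample $p$ from $\cG$.
\end{proof}

For $\eta_1,\eta_2,\ldots$ i.i.d.\ with law $P$ put
$$z_j=\sum_c\prod_{i\le j}(1-\eta_i(c)),\qquad\ell(\eta,\eta')=\ln(1-\eta\cdot\eta'),\qquad\mathfrak B(P)=\E_P\ln z_D-\frac d2\E_P\,\ell(\eta_1,\eta_2).$$
Let $\hat P$ be the law of the vector
\begin{equation}\label{eqBP}
\hat\eta(c)=z_D^{-1}\prod_{i\le D}(1-\eta_i(c)).
\end{equation}
Suppose that $\hat P=P$. Put i.i.d.\ vectors with law $P$ at depth $\omega$ of the Galton--Watson tree $T$, and propagate them to the root by~\eqref{eqBP}. These constructions are consistent in $\omega$. They define a joint law of $T$ and a root vector $\eta$.

\begin{lemma}\label{L:BP}
Almost surely, the distribution $P$ from Lemma~\ref{L:orbit} satisfies
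\begin{equation}\label{eqprops}
\E_P\,\ell(\eta_1,\eta_2)^2<\infty,\qquad\hat P=P,\qquad\E_P[\eta\mid T]=\bar\eta.
\end{equation}
Moreover, $\E\,\mathfrak B(P)\le s(d)$.
\end{lemma}
\begin{proof}
The variable $X$ converges in distribution to $\eta_1\cdot\eta_2$. So the first property follows from~\eqref{eqdiag}. In particular, $P$ has no atom at a corner of $\Sigma$, and all entries $1-\eta_i(c)$ are positive. By Lemma~\ref{L:attach}, the limiting Gibbs marginal on a random copy of a union of gadgets is therefore obtained by putting independent vectors with law $P$ on the terminals, conditioning on a proper coloring, and averaging over the permutations of the colors.

We can thus compute the limit law of $X$ after exposing the neighbors of neither, one or both of $u$ and $v$. It follows that $\eta\cdot\eta'$ has the same law whether $(\eta,\eta')$ is drawn from $P\otimes P$, $\hat P\otimes P$ or $\hat P\otimes\hat P$. Comparing $j$th moments gives $\E\|\int\eta^{\otimes j}\,d(\hat P-P)\|^2=0$ for all $j$. Hence $\hat P=P$.

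Next, condition on the depth-$\omega$ neighborhoods of $u$ and $v$ both being a given tree $\gamma$. The expectation of $X$ then tends to $\E\|\E_P[\eta\mid\partial^\omega T=\gamma]\|^2$. By Proposition~\ref{P:local} and color symmetry, it also tends to $1/k$. So $\E_P[\eta\mid\partial^\omega T]=\bar\eta$, and we let $\omega\to\infty$.

Finally, by uniform integrability,
$$\E[\chi(\deg u)Y]\to\sum_{j\ge0}\pr[D>j]\,\E\ln(z_j/z_{j+1})=\ln k-\E\ln z_D.$$
Together with~\eqref{eqdiag}, this gives $\E\,\mathfrak B(P)\le s(d)$.
\end{proof}

The next lemma contradicts Lemma~\ref{L:BP} and so proves Proposition~\ref{P:RSB}.

\begin{lemma}
If a fixed distribution $P\ne\delta_{\bar\eta}$ satisfies~\eqref{eqprops}, then $\mathfrak B(P)>s(d)$.
\end{lemma}
\begin{proof}
Let $(T_i,\eta_i)$ be independent copies of $(T,\eta)$ and write $\ell=\ell(\eta_1,\eta_2)$. Since $\hat P=P$, the variable $\ln(z_{D+1}/z_D)$ has the same law as $\ell$. Telescoping and the Cauchy--Schwarz inequality give $\E\ln^2(z_D/k)\le de^d\E\ell^2<\infty$.

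For a square integrable variable $\xi\le0$ and $x>0$ we have $0\le\ln\E_Te^{x\xi}-x\E_T\xi\le x^2\E_T\xi^2/2$. So we can let $\beta\to\infty$ in Lemma~\ref{L:1rsb} and then expand in $x$ by dominated convergence. This gives
\begin{equation}\label{eqexpand}
s(d)\le\mathfrak B(P)+\frac x2\Big(\E\Var_T\ln z_D-\frac d2\,\E\Var_T\ell\Big)+o(x)\qquad(x\downarrow0).
\end{equation}
It remains to show that the bracket is negative.

Given $D$ and the trees, take the Hoeffding decompositions in the independent variables $\eta_i$. Let $v_1$ be the expected variance of each first-order component of $\ell$, and let $v_2$ be that of its second-order component. Then $\E\Var_T\ell=2v_1+v_2$. Let $s_j$ be the expected total variance of the components of order $j$ of $\ln z_D$.

For each $i\le D$, $\ln z_D$ equals $\ell(\eta_i,\hat\eta_{-i})$ plus a term that does not involve $\eta_i$. Here $\hat\eta_{-i}$ is computed by~\eqref{eqBP} from the other vectors. By Poisson size-biasing and $\hat P=P$, it follows that $s_1=dv_1$ and $\sum_jjs_j=d(v_1+v_2)$. So the bracket in~\eqref{eqexpand} equals
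$$-\sum_{j\ge3}(j/2-1)s_j.$$

Suppose that this sum vanishes. Let $\eta,\eta'$ be conditionally independent copies given $T$. Since $\E[\eta\mid T]=\bar\eta$ and $P\ne\delta_{\bar\eta}$, the support of $(1-\eta,1-\eta')$ contains a pair $a\ne a'$ of positive vectors. They have the same sum, so they are not proportional. On the event $D=2k$, all mixed third differences of $\ln z_D$ vanish almost surely. By continuity, the logarithm of
$$y_j=\sum_{c\in[k]}a_c^{2k-j}(a'_c)^j\qquad(0\le j\le2k)$$
is therefore a quadratic polynomial in $j$, and it is strictly convex. Up to positive diagonal factors, the matrix $(y_{i+j})_{0\le i,j\le k}$ is then a Vandermonde matrix $(t^{ij})$ with $t>1$. So it has rank $k+1$. But it is a sum of $k$ matrices of rank one, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:overlap}]
The uniform distribution on $\cS(\G)$ is admissible for $(d,\infty)$. Corollary~\ref{C:conv} gives the convergence, the identities~\eqref{eqGG} and ultrametricity. For $d\le\dc$, Lemma~\ref{L:below} and~\eqref{eqmoments} give $\zeta_d=\delta_0$. For $d>\dc$, use Corollary~\ref{C:nonzero} and Proposition~\ref{P:RSB}.
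\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:PD}]
A suitable $q$ exists because $\zeta_d$ is not a point mass. Draw further independent random colorings $\boldsymbol\tau_1,\boldsymbol\tau_2,\ldots$. Let $\mathcal C_j$ be the set of colorings $\sigma$ for which $j$ is the least index with $R(\sigma,\boldsymbol\tau_j)\ge q$.

The joint moments of $\mu(\mathcal C_1),\ldots,\mu(\mathcal C_N)$ are probabilities of events involving finitely many overlaps. Since $\zeta_d(\{q\})=0$, Theorem~\ref{T:overlap} shows that these masses converge jointly. The $j$th limit is the frequency of the block with least element $j$ in the partition described after Theorem~\ref{T:Pan}, or zero if there is no such block. These frequencies sum to one, and their ranked sequence has law $\mathrm{PD}(x)$. Let $N\to\infty$ slowly with $n$, and make each remaining coloring a cluster of its own. This gives (2), and (1) follows from ultrametricity.
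\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} D.~Achlioptas, E.~Friedgut: A sharp threshold for $k$-colorability. Random Struct.\ Algorithms 14 (1999) 63--70.
\bibitem{AM} D.~Achlioptas, C.~Moore: Almost all graphs with average degree 4 are 3-colorable. J.~Comput.\ Syst.\ Sci.\ 67 (2003) 441--471.
\bibitem{ASS} M.~Aizenman, R.~Sims, S.~Starr: Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. Phys.\ Rev.~B 68 (2003) 214403.
\bibitem{ALWZ} R.~Alweiss, S.~Lovett, K.~Wu, J.~Zhang: Improved bounds for the sunflower lemma. Ann.\ Math.\ 194 (2021) 795--815.
\bibitem{AC} A.~Auffinger, W.-K.~Chen: On properties of Parisi measures. Probab.\ Theory Relat.\ Fields 161 (2015) 817--850.
\bibitem{Cond} V.~Bapst, A.~Coja-Oghlan, S.~Hetterich, F.~Ra\ss mann, D.~Vilenchik: The condensation phase transition in random graph coloring. Commun.\ Math.\ Phys.\ 341 (2016) 543--606.
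\bibitem{BGT} M.~Bayati, D.~Gamarnik, P.~Tetali: Combinatorial approach to the interpolation method and scaling limits in sparse random graphs. Ann.\ Probab.\ 41 (2013) 4080--4115.
\bibitem{BLM} S.~Boucheron, G.~Lugosi, P.~Massart: Concentration inequalities. Oxford University Press (2013).
\bibitem{Car} G.~Carenini: A polynomial scaling window for random $k$-SAT and a proof of the satisfiability conjecture. ECCC Report TR26-229 (2026).
\bibitem{Covers} A.~Coja-Oghlan: Upper-bounding the $k$-colorability threshold by counting covers. Electron.\ J.~Combin.\ 20 (2013) P32.
\bibitem{CEJ} A.~Coja-Oghlan, C.~Efthymiou, N.~Jaafari: Local convergence of random graph colorings. arXiv:1501.06301 (2015).
\bibitem{CKM} A.~Coja-Oghlan, T.~Kapetanopoulos, N.~M\"uller: The replica symmetric phase of random constraint satisfaction problems. arXiv:1802.09311 (2018).
\bibitem{CKPZ} A.~Coja-Oghlan, F.~Krzakala, W.~Perkins, L.~Zdeborov\'a: Information-theoretic thresholds from the cavity method. Adv.\ Math.\ 333 (2018) 694--795.
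\bibitem{CDGS} P.~Contucci, S.~Dommers, C.~Giardin\`a, S.~Starr: Antiferromagnetic Potts model on the Erd\H os--R\'enyi random graph. Commun.\ Math.\ Phys.\ 323 (2013) 517--554.
\bibitem{ER} P.~Erd\H os, A.~R\'enyi: On the evolution of random graphs. Publ.\ Math.\ Inst.\ Hungar.\ Acad.\ Sci.\ 5 (1960) 17--61.
\bibitem{GG} S.~Ghirlanda, F.~Guerra: General properties of overlap probability distributions in disordered spin systems. J.~Phys.~A 31 (1998) 9149--9155.
\bibitem{pnas} F.~Krzakala, A.~Montanari, F.~Ricci-Tersenghi, G.~Semerjian, L.~Zdeborov\'a: Gibbs states and the set of solutions of random constraint satisfaction problems. Proc.\ Natl.\ Acad.\ Sci.\ USA 104 (2007) 10318--10323.
\bibitem{NSS} D.~Nam, A.~Sly, Y.~Sohn: One-step replica symmetry breaking of random regular NAE-SAT I, II. arXiv:2011.14270, arXiv:2112.00152.
\bibitem{OAIMP} OpenAI: The M\'ezard--Parisi formula for diluted spin glasses. Preprint, github.com/openai/math (2026).
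\bibitem{OAIsat} OpenAI: A limiting satisfiability threshold for every fixed clause size; Variance of the random $k$-SAT hitting time; Computing the random 3-SAT threshold. Preprints, github.com/openai/math (2026).
\bibitem{Pultra} D.~Panchenko: The Parisi ultrametricity conjecture. Ann.\ Math.\ 177 (2013) 383--393.
\bibitem{Pbook} D.~Panchenko: The Sherrington--Kirkpatrick model. Springer (2013).
\bibitem{PPotts} D.~Panchenko: The M\'ezard--Parisi formula for diluted Potts models. arXiv:2611.20345 (2026).
\bibitem{Psat} D.~Panchenko: The satisfiability threshold for random $K$-SAT and the zero-temperature M\'ezard--Parisi formula. arXiv:2611.35973 (2026).
\bibitem{Pit} J.~Pitman: Combinatorial stochastic processes. Lecture Notes in Mathematics 1875, Springer (2006).
\bibitem{SS} A.~Sly, Y.~Sohn: Local geometry of NAE-SAT solutions in the condensation regime. arXiv:2305.17334 (2023).
\bibitem{SSZ} A.~Sly, N.~Sun, Y.~Zhang: The number of solutions for random regular NAE-SAT. Probab.\ Theory Relat.\ Fields 182 (2022) 1--109.
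\bibitem{Zak} P.~Zakharov: Threshold existence for random NAE-$k$-SAT and random hypergraph 2-colourability. arXiv:2611.01338 (2026).
\bibitem{ZK} L.~Zdeborov\'a, F.~Krzakala: Phase transitions in the coloring of random graphs. Phys.\ Rev.~E 76 (2007) 031131.
\end{thebibliography}

\end{document}
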